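\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{assO}{Assumption O}
\newtheorem*{assA}{Assumption A}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\newcommand\av[1]{\left\langle #1\right\rangle}
\newcommand\ind[1]{\mathbf{1}_{\{#1\}}}
\newcommand\OT{\overline{\Theta}}
\newcommand\om{\overline{m}}

\title[Randomized Greedy Edge Coloring]{Analysis of Randomized Greedy Edge Coloring with Local Empirical Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The edges of a simple graph with $N$ vertices and maximum degree $\Delta$ arrive in an order chosen by an adversary. The randomized greedy algorithm gives each edge a uniform color among those of a fixed palette that are still free at both endpoints. For general graphs it was not known to need fewer than the trivial $2\Delta{-}1$ colors. We study it through the empirical measures of the colors that are free in the neighborhood of each vertex.

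Against an oblivious adversary, we prove that $1.098\,\Delta$ colors suffice with high probability once $\Delta$ exceeds a fixed power of $\log N$. Against an adaptive adversary we find the exact threshold. A palette of $(e/(e{-}1){+}\eps)\Delta$ colors suffices when $\Delta/\log N$ is large, and one of $(e/(e{-}1){-}\eps)\Delta$ colors can be defeated with $\exp(O(\log^2\Delta))$ vertices. The lower bound confirms a prediction that Blikstad, Svensson, Vintan and Wajc made from simulations.
\end{abstract}

\maketitle

\hrule
\tableofcontents
\hrule

\section{Introduction}
Place an urn at each of the $N$ vertices of a graph with maximum degree $\Delta$, and fill every urn with $k$ balls, one of each color. The edges are presented one at a time. When an edge arrives, a color is drawn uniformly among those present in both of its urns. The edge takes this color, and the two corresponding balls are discarded. This is the \emph{randomized greedy algorithm} for online edge coloring. It \emph{fails} if some edge finds no color common to its two urns.

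Failure is impossible when $k\ge 2\Delta{-}1$. The problem is to know how much smaller $k$ can be. The answer depends on who chooses the edges.
\begin{enumerate}
\item {\sc Oblivious Adversary.}\\ The graph and the order of its edges are fixed beforehand.
\item {\sc Adaptive Adversary.}\\ Each edge is chosen after seeing the colors of the previous ones.
\end{enumerate}
If the urns were independent uniform sets, $k=(1{+}o(1))\Delta$ would be enough. But an urn whose neighbors are rich in some color tends to lose that color, and it passes the opposite imbalance to its later neighbors. One has to decide whether such imbalances die out.

\subsection{Online Edge Coloring in the Literature}
Bar-Noy, Motwani and Naor~\cite{BMN} showed that $2\Delta{-}1$ colors are needed online when $\Delta$ is small. They proposed the randomized greedy algorithm, and conjectured that it succeeds with $(1{+}o(1))\Delta$ colors against an oblivious adversary when $\Delta/\log N\to\infty$.

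Most later progress concerns other algorithms. See Cohen et al.~\cite{CPW} and Saberi and Wajc~\cite{SW} for vertex arrivals. For edge arrivals, Kulkarni et al.~\cite{KLSST} obtained the ratio $e/(e{-}1)$ by a reduction to locally tree-like graphs. Blikstad et al.\ reached $1{+}o(1)$, first with a randomized algorithm~\cite{BSVW24} and then with a deterministic one~\cite{BSVW25}.

Much less is known about the original algorithm. Dudeja, Goswami and Saks~\cite{DGS}, the closest earlier work, proved that it succeeds with $(1{+}\eps)\Delta$ colors when the order is uniformly random. They proved the same for any adversary when $N=O(\Delta)$, with a slight extension of this range. Before that, only trees had been analyzed. Blikstad et al.~\cite{BSVW25} showed that the algorithm does not improve on the trivial bound when $\Delta=O(\log N)$. They also reported experiments suggesting that, for larger degrees, an adaptive adversary forces $e\Delta/(e{-}1)$ colors. To our knowledge this had not been proved, and no ratio below $2$ was known for the algorithm on general graphs in adversarial order.

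\subsection{Results}
Two constants appear,
\[
\alpha_o=\frac{1}{1-e^{-4\pi/\sqrt{27}}}=1.0977\ldots\qquad\text{and}\qquad\alpha_a=\frac{e}{e-1}=1.5819\ldots
\]

\subsection*{Oblivious Adversaries}
Theorem~\ref{ThObl} shows that, for $k\ge(\alpha_o{+}\eps)\Delta$, the probability of failure is at most $N^2\exp(-\Delta^\gamma)$, where $\gamma>0$ is a small absolute constant. The bound holds for every graph and every order. It does not decide the $1{+}o(1)$ conjecture of~\cite{BMN}, and no lower bound for oblivious adversaries is proved here.

\subsection*{The Adaptive Threshold}
Theorems~\ref{ThUp} and~\ref{ThLow} show that the threshold for $k/\Delta$ is exactly $\alpha_a$ whenever $\log N=o(\Delta)$ and $\log^2\Delta=o(\log N)$. Together with Theorem~\ref{ThObl}, they show that adaptivity makes the adversary strictly stronger.

\subsection*{Methods}
Our setup resembles, and borrows terminology from, the analysis by Sun and Robert~\cite{SR} of urns on graphs of large degree. They attach an empirical measure to each neighborhood, and show that these measures solve a closed system up to martingales that vanish as the degree grows. No expansion or girth is needed, which is what an adversarial graph calls for. They conclude with Gr\"onwall's inequality on a bounded time interval. Here an error can travel along arbitrarily long sequences of edges, so we use two stability arguments.
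\begin{enumerate}
\item {\sc Contraction.} Above $\alpha_a$, the system contracts for a suitable convex functional, vertex by vertex.
\item {\sc Stability in $\ell^2$.} Between $\alpha_o$ and $\alpha_a$, the linearized system is still stable in $\ell^2$. To use this fact, we hide the difference between two colors. The hidden information is exactly an Ising model, and $\ell^2$-stability turns out to be its high temperature condition.
\end{enumerate}

\subsubsection*{Literature}
Rescaled indicators of free colors are used as martingales in~\cite{BSVW24,BSVW25}. The stability threshold behind $\alpha_a$ is that of the tree recurrences of~\cite{KLSST}. The gap between $\alpha_a$ and $\alpha_o$ is analogous to the gap between the uniqueness and Kesten--Stigum thresholds on trees. Proposition~\ref{PropIsing} uses Bochner's method, see Boudou et al.~\cite{BCDP}, with a signed two-spin estimate in the manner of Wang~\cite{Wang} and Boban et al.~\cite{BLO}. We include a proof of it but claim no novelty for it.

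\subsection{Outline of the Paper}
Section~\ref{SecMod} fixes the model and the notation. Section~\ref{SecEvol} defines the local empirical measures and proves the stability of the linearized system. Oblivious adversaries are treated in Section~\ref{SecObl}. Section~\ref{SecAd}, which uses only Lemma~\ref{LemZ} from the earlier results, treats adaptive ones.

\section{The Stochastic Model}\label{SecMod}

\subsection{Graphs and Adversaries}
The vertex set $V$ has $N\ge2$ elements. The edges form a \emph{simple} graph with degrees at most $\Delta$. An edge is identified with its arrival time in $\{1,2,\ldots\}$, so $f<e$ means that $f$ arrives before $e$. We write $e-$ for the time $e{-}1$.

The urn $F_u(t)\subset[k]=\{1,\ldots,k\}$ is the set of colors not used at $u$ by the first $t$ edges. The edge $e=uv$ draws its color uniformly from a set of size
\[
m_e=|F_u(e-)\cap F_v(e-)|.
\]
Let $n_u(t)$ be $k$ minus the degree of $u$ at time $t$. Before any failure, $n_u(t)=|F_u(t)|$. The history up to time $t$ is $\mathcal F_t$. One of the following two assumptions is in force.

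\medskip\hrule
\begin{assO}[Oblivious]
The sequence of edges is deterministic.
\end{assO}
\begin{assA}[Adaptive]
The edge arriving at time $t$ is $\mathcal F_{t-1}$-measurable.
\end{assA}
\hrule\medskip

\noindent
Randomized adversaries reduce to these cases by conditioning on their private randomness. We always assume $\Delta\le k\le2\Delta$, since the other cases are trivial.

\subsection{Notation and a Matrix Inequality}
For a function $h$ on $[k]$, let $\av{h}=k^{-1}\sum_ch(c)$. The Euclidean norm is $|\cdot|$, the operator norm is $\|\cdot\|$, and $\preceq$ is the order on symmetric matrices. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ are absolute, and $C$ may change from line to line. The degree $\Delta$ is taken large enough in terms of $\eps$ only, never in terms of $N$.

We will need the matrix Freedman inequality, Theorem~1.2 of Tropp~\cite{Tropp}, in the following form.

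\begin{prop}\label{PropFr}
Let $(Y_t)$ be a finite martingale difference sequence of symmetric $d\times d$ matrices. If $\|Y_t\|\le\rho$ for all $t$ and $\|\sum_t\E(Y_t^2\mid\mathcal F_{t-1})\|\le v$ almost surely, then, for $x>0$,
\[
\P\Big(\Big\|\sum_tY_t\Big\|\ge x\Big)\le2d\exp\Big(-\frac{x^2/2}{v+\rho x/3}\Big).
\]
\end{prop}

\section{Evolution Equations}\label{SecEvol}

\subsection*{Local Empirical Measures}
Let $\tau_0$ be the first edge with $m_e<k/200$, and $\tau_0=\infty$ if there is none. In the latter case the algorithm succeeds. For $t<\tau_0$, the \emph{local empirical measure} at $u$ is the measure on $[k]$ with masses
\[
\Lambda_u(t,c)=\sum_{e=uv\le t}\frac{\ind{c\in F_v(e-)}}{m_e}.
\]
It records the urns of the neighbors of $u$ at the times when they meet $u$. Put
\[
Z_u(t,c)=\ind{c\in F_u(t)}\,e^{\Lambda_u(t,c)}.
\]
Then $0\le\Lambda_u\le200$ and $0\le Z_u\le e^{200}$, and we have the system
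\begin{equation}\label{Sys}
\Lambda_u(t)=\sum_{e=uv\le t}\frac{Z_v(e-)\,e^{-\Lambda_v(e-)}}{m_e},\qquad
|F_u\cap F_v|=k\av{Z_uZ_v\,e^{-\Lambda_u-\Lambda_v}}.
\end{equation}
The factors $Z_u$ are the noise of this system. The next lemma says that the noises of distinct vertices are almost orthogonal.

\begin{lemma}\label{LemZ}
Under Assumption~A, let $\Delta^{-1/2}\le\eta\le1$. Let $\Omega_\eta$ be the event that
\[
|\av{Z_u(s)}-1|\le\eta\quad\text{and}\quad|\av{Z_u(s)Z_v(t)}-1|\le\eta
\]
for all $u\ne v$ and all $s,t<\tau_0$. Then $\P(\Omega_\eta^c)\le2N^2(\Delta{+}1)^2\exp(-\eta^2\Delta/C)$.
\end{lemma}

\begin{proof}
Since $Z_v(0)=1$, the first inequality is a case of the second. Fix $u\ne v$ and $0\le i,j\le\Delta$. Freeze $Z_u$ after the $i$th edge of $u$, freeze $Z_v$ after the $j$th edge of $v$, and freeze both at time $\tau_0{-}1$. Let $X=\av{Z_uZ_v}$. This process starts at $1$ and moves at no more than $2\Delta$ times, which are predictable.

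Suppose that $Z_u$ is updated at an edge $e=uw$, and let $h=\ind{c\in F_w(e-)}/m_e$. A non-zero value $Z_u(c)$ is multiplied by $e^h$ with probability $1{-}h$, and is set to $0$ otherwise. One color changes by $O(1)$ and the others by $O(1/k)$, so the increments of $X$ are $O(1/k)$. Since $e^h(1{-}h)=1+O(k^{-2})$, their conditional means are $O(k^{-2})$, except at the edge $uv$, which occurs at most once. The total drift is therefore $O(1/k)$. Apply Azuma's inequality along these $2\Delta$ times, then take a union bound over $u,v,i,j$.
\end{proof}

\subsection{A Heuristic Description}
This subsection is not used in the proofs. If every $Z_u$ is replaced by $1$, Relation~\eqref{Sys} has the approximate solution $\Lambda_u=\log(k/n_u)$, the same for all colors. A small perturbation $b_u$ of it evolves as
\[
b_u(t)\approx-\sum_{e=uv\le t}\frac{b_v(e-)}{n_u(e-)}.
\]
The weights add up to at most $\log(k/(k{-}\Delta))$, which is below $1$ exactly when $k>\alpha_a\Delta$. An adaptive adversary can align the signs of the errors, so the supremum norm is the relevant one. An oblivious adversary cannot do so, and errors should then add in $\ell^2$.

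\subsection{The Linearized System}\label{SecLin}
Under Assumption~O, fix a time $T$ and let $E$ be the set of the first $T$ edges. For $z\in\R^E$ and $e=uv\in E$, put
\[
s_u(e)=\sum_{f\ni u,\ f<e}z_f,\qquad\om_e=\frac{n_u(e-)\,n_v(e-)}{k}.
\]
Let $A$ be the adjacency matrix of $(V,E)$ and $H$ its unsigned $V\times E$ incidence matrix. Two symmetric $E\times E$ matrices $B$ and $\OT$ are defined by
\begin{equation}\label{DefB}
z^\top Bz=\sum_{e=uv\in E}\frac{s_u(e)s_v(e)}{\om_e},\qquad
\OT=\frac2k\Big(I-H^\top(kI+A)^{-1}H\Big).
\end{equation}
If $D=\operatorname{diag}(n_v(T))$, then $kI+A=D+HH^\top$. Woodbury's identity gives
\begin{equation}\label{Inv}
\OT^{-1}=\frac k2\big(I+H^\top D^{-1}H\big).
\end{equation}
In particular $\OT$ is positive definite and $\|\OT\|\le2/k$.

\begin{prop}[Stability]\label{PropStab}
For $\eps>0$ there is $\eps_1\in(0,1)$ such that, if $k\ge(\alpha_o{+}\eps)\Delta$,
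\[
\OT^{1/2}B\,\OT^{1/2}\succeq-(1-\eps_1)I.
\]
\end{prop}

\begin{proof}
Constants in this proof may depend on $\eps$. Fix $z\in\R^E$. Let $b_u(t)$ be the sum of $z_f$ over the edges $f\le t$ at $u$, divided by $n_u(t)$. At an edge $e=uv$, write $b_u,b_v,n_u,n_v$ for the values at time $e-$, and set $\xi_e=z_e+b_u+b_v$. Then
\begin{equation}\label{Upd}
b_u(e)=b_u+\frac{\xi_e-b_v}{n_u-1}.
\end{equation}
At this edge, $n_ub_u^2$ increases by $b_u^2+2b_uz_e+(b_u{+}z_e)^2/(n_u{-}1)$. We sum these increments and drop the last terms. With Relation~\eqref{Inv}, this gives
\begin{equation}\label{Sq}
\frac2k\,z^\top\big(\OT^{-1}+B\big)z=|z|^2+\sum_vn_v(T)b_v(T)^2+2\sum_{e=uv}b_ub_v\ \ge\ |\xi|^2.
\end{equation}

It remains to bound $z$ by $\xi$. Let $q=1-1/(\alpha_o{+}\eps)$, so that all ratios $n_u/k$ lie in $[q,1]$. The definition of $\alpha_o$ gives
\[
\log\frac1q<\frac{4\pi}{\sqrt{27}}=\int_0^\infty\frac{dg}{1-g+g^2}.
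\]
Hence, for some $\delta>0$, the solution of
\[
xg'(x)=1+\delta-g(x)+g(x)^2,\qquad g(q)=0,
\]
is finite, smooth and non-negative on $[q,1]$. Define the energy
\[
\mathcal H(t)=\sum_vn_v(t)\,g\big(n_v(t)/k\big)\,b_v(t)^2.
\]
Write $g_u=g(n_u/k)$. When $n_u$ decreases by one, $n_ug_u$ decreases by $1+\delta+g_u^2+O(1/k)$. By Relation~\eqref{Upd}, the increment of $\mathcal H$ at $e=uv$ is
\begin{multline*}
-\delta(b_u^2+b_v^2)-(g_ub_u+b_v)^2-(g_vb_v+b_u)^2\\
+2\xi_e(g_ub_u+g_vb_v)+O\big((b_u^2+b_v^2+\xi_e^2)/k\big).
\end{multline*}
This is at most $-\frac\delta2(b_u^2+b_v^2)+C\xi_e^2$. Since $\mathcal H(0)=0\le\mathcal H(T)$, we obtain $\sum_e(b_u^2+b_v^2)\le C|\xi|^2$, and therefore $|z|^2\le C|\xi|^2$.

Finally $\OT^{-1}\preceq CkI$, because $\|H\|^2\le2\Delta$. Relation~\eqref{Sq} now yields $\OT^{-1}+B\succeq\eps_1\OT^{-1}$ for some $\eps_1\in(0,1)$.
\end{proof}

\section{Results for Oblivious Adversaries}\label{SecObl}

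\begin{theorem}[Oblivious Upper Bound]\label{ThObl}
There is an absolute constant $\gamma>0$ with the following property. Let $\eps>0$, let $\Delta\ge\Delta_0(\eps)$ and $k\ge(\alpha_o{+}\eps)\Delta$. Under Assumption~O, the randomized greedy algorithm fails with probability at most $N^2\exp(-\Delta^\gamma)$.
\end{theorem}

We will show that every local empirical measure stays nearly uniform, by comparing the colors two at a time. Lemma~\ref{LemKempe} identifies the conditional law of two colors as an Ising model. Proposition~\ref{PropIsing} gives concentration for such a model under a spectral condition. Lemmas~\ref{LemFact} to~\ref{LemCount} compare the random interaction matrix with the matrix of Proposition~\ref{PropStab}, and Proposition~\ref{PropReg} deduces the spectral condition.

\medskip
Throughout the section, $\eta=\Delta^{-1/4}$. Note that $\Delta/k\le0.92$ and $n_u/k\ge0.089$. A time $t$ is \emph{good} if $t<\tau_0$ and, for all $u\ne v$ and all colors $c,c'$,
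\[
|\av{Z_u(t)}-1|\le\eta,\quad|\av{Z_u(t)Z_v(t)}-1|\le\eta,\quad|\Lambda_u(t,c)-\Lambda_u(t,c')|\le\eta.
\]
At a good time, the identity $n_u=k\av{Z_ue^{-\Lambda_u}}$ and Relation~\eqref{Sys} give
\begin{equation}\label{Good}
e^{-\Lambda_u(t,c)}=\frac{n_u(t)}k\big(1+O(\eta)\big),\qquad|F_u(t)\cap F_v(t)|=\frac{n_u(t)n_v(t)}k\big(1+O(\eta)\big).
\end{equation}
Since $0.089^2>1/200$, this implies $t{+}1<\tau_0$. Let $\tau\ge1$ be the first time that is not good. It is a stopping time, and the algorithm succeeds if $\tau=\infty$.

Until the proof of the theorem, we fix a time $T$ and two colors $c\ne c'$, and we use the notation of Section~\ref{SecLin}. We also set
\[
\ell_0=\lfloor a\log\Delta\rfloor,\qquad L=\lfloor\Delta^{a/20}\rfloor,
\]
where the absolute constant $a\in(0,1)$ is chosen in Lemma~\ref{LemCount}.

\subsection{An Ising Model on Kempe Chains}
Suppose that all edges of $E$ are colored. Those with color $c$ or $c'$ form vertex-disjoint paths and even cycles, called \emph{chains}. Let $\mathcal G$ be the $\sigma$-field generated by the coloring of $E$ when $c$ and $c'$ are identified. It determines the chains. It also determines the number $m_e^\circ$ of colors other than $c,c'$ available to each edge $e$.

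Given $\mathcal G$, each chain has two possible colorings. Let $\Pi$ be the matrix with rows indexed by $E$ and one column per chain. The column alternates between $+1$ and $-1$ along the chain, equals $+1$ on its earliest edge, and vanishes elsewhere. The coloring is encoded by a vector $\sigma$ of signs, one per chain, such that $z=\Pi\sigma$ is $+1$ on edges of color $c$ and $-1$ on edges of color $c'$. For this $z$,
\begin{equation}\label{Spin}
s_u(e)=\ind{c'\in F_u(e-)}-\ind{c\in F_u(e-)}.
\end{equation}
As a function of $\sigma$, this is either $0$ or $\pm\sigma_i$, where $i$ is the chain containing $u$.

\begin{lemma}\label{LemKempe}
On the event that $E$ is colored and $m_e^\circ\ge1$ for all $e\in E$, the law of $\sigma$ given $\mathcal G$ is proportional to
\[
\exp\Big(-\frac12\sum_{e=uv\in E}\log\big(1+1/m_e^\circ\big)\,s_u(e)s_v(e)\Big).
\]
\end{lemma}

\begin{proof}
Every $\sigma$ gives a proper coloring, and a proper coloring has probability $\prod_e1/m_e$. The number of colors of $\{c,c'\}$ in $F_u(e-)$ does not depend on $\sigma$. If it is $0$ or $2$ at one endpoint of $e$, then $m_e$ does not depend on $\sigma$, and $s_u(e)s_v(e)=0$. If it is $1$ at both endpoints, then $m_e=m_e^\circ{+}1$ when $s_u(e)s_v(e)=1$, and $m_e=m_e^\circ$ when $s_u(e)s_v(e)=-1$.
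\end{proof}

\begin{prop}\label{PropIsing}
There is an absolute constant $C_0$ such that the following holds. Let $\kappa\in(0,1)$, and let $J$ be a symmetric matrix with zero diagonal satisfying
\[
J\succeq-(1-\kappa)I,\qquad\max_i\sum_jJ_{ij}^2\le\kappa/C_0.
\]
If the vector of signs $\sigma$ has a law proportional to $\exp(-\sigma^\top J\sigma/2)$, then, for all $\theta\ne0$ and $x>0$,
\[
\P\big(|\theta\cdot\sigma|\ge x\big)\le15\exp\big(-x\sqrt{\kappa/12}\,/\,|\theta|\big).
\]
\end{prop}

\begin{proof}
Let $\mu_i$ and $v_i=1-\mu_i^2$ be the mean and the variance of $\sigma_i$ given the other signs. Let $\partial_if$ be half the difference between the values of $f$ at $\sigma_i=1$ and at $\sigma_i=-1$. The operator $Q_if=(\sigma_i-\mu_i)\partial_if$ is an orthogonal projection, and $\E(Q_if)^2=\E\,v_i(\partial_if)^2$. We first show that, for $i\ne j$,
\begin{equation}\label{Two}
\E(Q_if\,Q_jf)\ge J_{ij}\,\E(v_iv_j\,\partial_if\,\partial_jf)-CJ_{ij}^2\,\E\big((Q_if)^2+(Q_jf)^2\big).
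\end{equation}

Condition on the remaining signs and write $r=J_{ij}$, which is small. The pair has a law $\nu$ proportional to $\exp(h_i\sigma_i+h_j\sigma_j-r\sigma_i\sigma_j)$. Put $W=(\cosh h_i\cosh h_j)^{-2}$. Comparing with the case $r=0$ gives, uniformly in $h_i,h_j$,
\[
\nu(\sigma)(\sigma_i-\mu_i)(\sigma_j-\mu_j)=\sigma_i\sigma_j\frac W4\big(1+O(|r|)\big),\qquad v_iv_j=W\big(1+O(|r|)\big).
\]
Moreover $\mu_j=\tanh(h_j-r\sigma_i)$, and $\sigma_i-\mu_i$ is orthogonal to $\sigma_j$. Therefore
\[
\E_\nu(\sigma_i-\mu_i)(\sigma_j-\mu_j)=-\partial_i\mu_j\,\E_\nu v_i=rW\big(1+O(|r|)\big).
\]
Write $\partial_if=y_i+y\sigma_j$ and $\partial_jf=y_j+y\sigma_i$ with constants $y_i,y_j,y$. These three estimates show that $\E_\nu(Q_ifQ_jf)-r\,\E_\nu(v_iv_j\partial_if\partial_jf)$ equals
\[
W\Big(y^2+O\big(|r|y^2+|ry|(|y_i|+|y_j|)+r^2|y_iy_j|\big)\Big)\ \ge\ W\Big(\frac{y^2}2-Cr^2(y_i^2+y_j^2)\Big).
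\]
Now $y_i^2\le2(\partial_if)^2+2y^2$ and $W\le2v_i$, and likewise for $j$. Relation~\eqref{Two} follows.

Let $Q=\sum_iQ_i$. Sum Relation~\eqref{Two} over $i\ne j$, and apply the lower bound on $J$ to the vector $(v_i\partial_if)$. Since $v_i\le1$, we get $\E(Qf)^2\ge\frac\kappa2\E(fQf)$ if $C_0$ is large enough. The non-zero eigenvalues of $Q$ are thus at least $\kappa/2$. Its kernel consists of the constants, so
\[
\operatorname{Var}(f)\le\frac2\kappa\sum_i\E(Q_if)^2.
\]

We finish with the argument of Aida and Stroock~\cite{AS}. Let $\phi(\lambda)=\E\,e^{\lambda\theta\cdot\sigma}$. For $\lambda|\theta|\le1$, the choice $f=e^{\lambda\theta\cdot\sigma/2}$ gives $(1-6\lambda^2|\theta|^2/\kappa)\,\phi(\lambda)\le\phi(\lambda/2)^2$. By symmetry $\phi'(0)=0$. Iterating from $\lambda=\sqrt{\kappa/12}/|\theta|$ then gives $\phi(\lambda)\le e^2$, and Markov's inequality concludes.
\end{proof}

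\subsection{The Spectrum of the Interaction}
The interaction matrix in Lemma~\ref{LemKempe} is close to $\Pi^\top B\Pi$. The sparse random matrix $\Pi\Pi^\top$ is far from $\OT$ in norm. The two can be compared only after the smoothing provided by $B$, which the next lemma isolates.

\begin{lemma}\label{LemFact}
There are deterministic matrices $R$, with $N\Delta$ rows, and $S$, symmetric with $\|S\|\le1$, such that $B=R^\top SR$. The matrix $R$ and its columns $(r_f)_{f\in E}$ satisfy
\[
\|R\|^2\le C\Delta,\qquad|r_f|^2\le\Delta^{-1/3},\qquad\Big\|\sum_{f\in E'}r_fr_f^\top\Big\|\le C\log\Delta,
\]
for every $E'\subset E$ of maximum degree at most $2$.
\end{lemma}

\begin{proof}
We use the classical square root of the summation matrix, see Bennett~\cite{Bennett}. Let $\Gamma$ be the lower triangular $\Delta\times\Delta$ matrix with $\Gamma_{i+j,i}=\binom{2j}{j}4^{-j}\le(j{+}1)^{-1/2}$. These are the coefficients of $(1{-}x)^{-1/2}$, so $\Gamma^2$ maps a vector to its partial sums. We have $\|\Gamma\|\le2\sqrt\Delta$, and the rows and columns of $\Gamma$ have squared norm at most $1+\log\Delta$.

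For $z\in\R^E$, let $z^u\in\R^\Delta$ list the values of $z$ on the edges at $u$ in order of arrival, padded with zeros. Put $\Psi z=(\Gamma z^u)_{u\in V}$. Let $d_u(e)$ be the number of edges at $u$ before $e$. Define a symmetric matrix $K$ on $(\R^\Delta)^V$ by
\[
w^\top Kw=\sum_{e=uv\in E}\frac{(\Gamma w^u)_{d_u(e)}\,(\Gamma w^v)_{d_v(e)}}{\om_e},
\]
where coordinates of index $0$ are zero. Then $B=\Psi^\top K\Psi$, and $\|K\|\le C\|\Gamma\|^2/k\le C$.

Suppose that $w$ is supported by the block of one vertex $u$. For $e=uv$, the block $v$ of $Kw$ is a row of $\Gamma$, or zero, multiplied by $(\Gamma w^u)_{d_u(e)}/(2\om_e)$. The other blocks vanish. Hence $|Kw|^2\le C\Delta^{-1}\log\Delta\,|w|^2$.

Take $R=(K^2)^{1/4}\Psi$ and $S=\operatorname{sign}(K)$. The first bound follows from $\|\Psi\|^2\le8\Delta$. The column $\psi_f$ of $\Psi$ is supported by two blocks, so
\[
|r_f|^2\le|\psi_f|\,|K\psi_f|\le C\Delta^{-1/2}\log^{3/2}\Delta.
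\]
Finally, $|\Psi z|^2\le4(1+\log\Delta)|z|^2$ when $z$ is supported by $E'$, which gives the last bound.
\end{proof}

A \emph{pattern} $P$ of length $\ell$ is a walk $(v_0,\ldots,v_\ell)$ in $(V,E)$ together with one of the two colorings $\chi$ of its edges that alternate between $c$ and $c'$. The walk must be a path, or a cycle of even length $\ell\ge4$.

Let $I_P(t)$ be the indicator of the following event: each edge $e\le t$ of $P$ has color $\chi(e)$, and for each edge $e>t$ of $P$ the color $\chi(e)$ is free at both endpoints at time $t$. We call $P$ \emph{realized} if $I_P(T)=1$. Put $\pi_P(t)=\P(I_P(t)=1\mid\mathcal F_{t-1})$ if $I_P(t{-}1)=1$, and $\pi_P(t)=1$ otherwise. Define
\[
M_P(t)=I_P(t)\Big/\prod_{s\le t}\pi_P(s),
\]
and stop this process at $\tau\wedge T$. Lastly, let
\[
\omega_P=\prod_{e\in P}\Big(\frac1k+\ind{e\le\tau\text{ and }e\text{ has color }\chi(e)}\Big).
\]

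\begin{lemma}\label{LemPat}
If $P$ has length $\ell\le\Delta^{1/10}$, then $M_P$ is a martingale starting at $1$, and $k^{-\ell}M_P(t)\le C^\ell\omega_P$ for all $t$. On $\{\tau\ge T\}$,
\[
k^{-\ell}M_P(T)=\big(1+O(\ell\eta)\big)I_P(T).
\]
\end{lemma}

\begin{proof}
Let $s\le\tau\wedge T$ with $I_P(s{-}1)=1$. If the edge $s$ belongs to $P$, then $\pi_P(s)=1/m_s$. Otherwise at most two colors are forbidden to it, so $\pi_P(s)\ge1-400/k$, and $\pi_P(s)=1$ unless $s$ meets a vertex of $P$. In all cases $\pi_P(s)>0$, which gives the martingale property.

Suppose that $s$ has exactly one endpoint $u$ in $P$. Then $1-\pi_P(s)$ is the sum of the increments of $\Lambda_u(\cdot,\chi(e))$ at time $s$, over the edges $e>s$ of $P$ at $u$. There are at most $(\ell{+}1)\Delta$ such edges $s$. Since the graph is simple, at most $(\ell{+}1)^2$ edges have both endpoints in $P$. Consequently, if $t\le\tau\wedge T$ and $I_P(t)=1$,
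\[
\log M_P(t)=\sum_{e\in P,\ e\le t}\log m_e+\sum_{e\in P}\sum_{u\in e}\Lambda_u\big(t\wedge(e-),\chi(e)\big)+O(\ell^2/\Delta).
\]
The upper bound follows from $m_e\le k$ and $\Lambda_u\le200$. If $t=T\le\tau$, Relation~\eqref{Good} shows that each edge of $P$ contributes $\log k+O(\eta)$.
\end{proof}

\begin{lemma}\label{LemCount}
The constant $a$ can be chosen so that the following holds. Let $\mathcal P$ be a deterministic set of patterns of length $\ell\le2\ell_0$. In each $P\in\mathcal P$ mark two edges $f,f'$, possibly equal, and put $X_P=(r_fr_{f'}^\top+r_{f'}r_f^\top)/2$. Then
\[
\P\Big(\tau\ge T,\ \Big\|\sum_{P\in\mathcal P}\big(I_P(T)-k^{-\ell}\big)X_P\Big\|>2\Delta^{-1/10}\Big)\le2N\Delta\exp(-\Delta^{1/10}).
\]
\end{lemma}

\begin{proof}
Put $D_P=(r_fr_f^\top+r_{f'}r_{f'}^\top)/2$. Then
\[
\|X_P\|\le\Delta^{-1/3},\qquad\pm X_P\preceq D_P,\qquad X_P^2\preceq\Delta^{-1/3}D_P.
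\]
For a given vertex and a given color, the factors appearing in $\omega_P$ sum to at most $2$ over the edges at this vertex. We can therefore sum $\omega_P$ one edge at a time. Over the patterns containing a given vertex, the sum is at most $C^\ell$. Over those containing a given edge $f$, it is at most $C^\ell(1/k+\ind{f\in E'})$, where $E'$ is the set of edges colored $c$ or $c'$ by time $\tau\wedge T$. Lemma~\ref{LemFact} then gives, for every outcome,
\begin{equation}\label{Mass}
\Big\|\sum_P\omega_PD_P\Big\|\le C^\ell\log\Delta.
\end{equation}

Let $y_P(t)$ be the increment of $k^{-\ell}M_P$ at time $t$, and let $Y_t=\sum_Py_P(t)X_P$. Only patterns containing an endpoint of the edge $t$ contribute. By Lemma~\ref{LemPat}, $\sum_P|y_P(t)|\le C^\ell$, and so $\|Y_t\|\le C^\ell\Delta^{-1/3}$. The Cauchy--Schwarz inequality gives
\[
Y_t^2\preceq\Big(\sum_P|y_P(t)|\Big)\sum_P|y_P(t)|X_P^2\preceq C^\ell\Delta^{-1/3}\sum_P|y_P(t)|D_P.
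\]
For $t\le\tau\wedge T$ we have
\[
\E\big(|y_P(t)|\mid\mathcal F_{t-1}\big)=2k^{-\ell}M_P(t{-}1)\big(1-\pi_P(t)\big),
\]
and the sum of $1-\pi_P(t)$ over these times is at most $C\ell$. With Relation~\eqref{Mass}, we obtain
\[
\Big\|\sum_t\E(Y_t^2\mid\mathcal F_{t-1})\Big\|\le C^\ell\Delta^{-1/3}\log\Delta.
\]

Choose $a$ so small that all the factors $C^\ell$ of this proof are at most $\Delta^{1/100}$. Proposition~\ref{PropFr} applies with $\rho=v=\Delta^{-0.32}$ and $x=\Delta^{-1/10}$. Outside an event of the stated probability, it gives $\|\sum_Pk^{-\ell}(M_P(T)-1)X_P\|\le\Delta^{-1/10}$. On $\{\tau\ge T\}$ we can now replace $k^{-\ell}M_P(T)$ by $I_P(T)$. Since $I_P(T)\le\omega_P$ there, Lemma~\ref{LemPat} and Relation~\eqref{Mass} bound the error by $C^\ell\eta\log\Delta\le\Delta^{-1/10}$.
\end{proof}

Let $\mathcal R$ be the $\mathcal G$-measurable event that $E$ is colored and
\begin{enumerate}
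\item[(R1)] $|m_e^\circ/\om_e-1|\le\Delta^{-1/5}$ for all $e\in E$;
\item[(R2)] every chain has at most $L$ edges;
\item[(R3)] $\Pi^\top B\Pi\succeq-(1-\eps_1/2)I$, with $\eps_1$ as in Proposition~\ref{PropStab}.
\end{enumerate}

\begin{prop}\label{PropReg}
We have $\P(\{\tau\ge T\}\setminus\mathcal R)\le N\exp(-L/20)$.
\end{prop}

\begin{proof}
We work on $\{\tau\ge T\}$, where (R1) follows from Relation~\eqref{Good}. Since $\E M_P(T)=1$, Lemma~\ref{LemPat} shows that $\P(\tau\ge T,\,I_P(T)=1)\le2k^{-L}$ for a pattern of length $L$. There are at most $2N\Delta^L$ such patterns, so (R2) fails with probability at most $4N\cdot0.92^L$. From now on we assume (R2), as well as the bound of Lemma~\ref{LemCount} for the $O(\ell_0)$ families used below. The excluded events have the required total probability.

\medskip\noindent\emph{Step 1: expansion along paths.}
For $\ell\ge2$, let $\Theta_\ell(f,f')$ be the number of realized path patterns of length $\ell$ with first edge $f$ and last edge $f'$. This matrix is symmetric. Let $\Theta_1$ be the diagonal indicator of the edges of the chains; it is half the corresponding count for $\ell=1$. The two matrices
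\[
\Pi\Pi^\top\qquad\text{and}\qquad\sum_{\ell\le2\ell_0}(-1)^{\ell-1}\Theta_\ell
\]
are block diagonal with one block per chain. They agree on every chain that is a path with at most $2\ell_0$ edges. On any other chain their entries differ by at most $3$, so the blocks differ by at most $3L$ in norm.

Each edge of such an exceptional chain is the first edge of a realized path pattern of length $\ell_0$, or of a realized cycle pattern of length at most $2\ell_0$. Let $\Xi$ be the diagonal matrix that counts these realized patterns by their first edge. Then
\begin{equation}\label{Exp}
\Pi\Pi^\top\preceq\sum_{\ell\le2\ell_0}(-1)^{\ell-1}\Theta_\ell+3L\,\Xi.
\end{equation}

\medskip\noindent\emph{Step 2: averaging.}
Multiply Relation~\eqref{Exp} by $R$ on the left and by $R^\top$ on the right. By Lemma~\ref{LemCount}, each indicator $I_P(T)$ can be replaced by $k^{-\ell}$, with a total error $O(L\ell_0\Delta^{-1/10})$.

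At most $4\Delta^{\ell-1}$ path patterns and $4\Delta^{\ell-2}$ cycle patterns of length $\ell$ start with a given edge. So $\Xi$ is replaced by a matrix of norm $O(0.92^{\ell_0}/k+\ell_0/k^2)$.

The matrix $\Theta_1$ is replaced by $(2/k)I$. For $\ell\ge2$, the matrix $H^\top A^{\ell-2}H$ counts all walks of length $\ell$ by their first and last edges. The walks with a repeated vertex contribute a symmetric matrix with row sums $O(\ell^2\Delta^{\ell-2})$. So $\Theta_\ell$ is replaced by $2k^{-\ell}H^\top A^{\ell-2}H$, up to $O(\ell^2/k^2)$ in norm. Since $\|A\|\le0.92k$, Definition~\eqref{DefB} gives
\[
\frac2kI+\sum_{\ell\ge2}(-1)^{\ell-1}\,2k^{-\ell}H^\top A^{\ell-2}H=\OT,
\]
and the terms with $\ell>2\ell_0$ have total norm $O(0.92^{\ell_0}/k)$. Using $\|R\|^2\le C\Delta$, we conclude that
\[
R\,\Pi\Pi^\top R^\top\preceq R\,\OT R^\top+\zeta I,\qquad\zeta=CL\big(\ell_0\Delta^{-1/10}+0.92^{\ell_0}\big).
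\]
As $\log(1/0.92)>1/20$, the number $\zeta$ tends to $0$ when $\Delta\to\infty$.

\medskip\noindent\emph{Step 3: conclusion.}
Put $G_0=(R\,\OT R^\top)^{1/2}$ and $G=(G_0^2+\zeta I)^{1/2}$. Then $\|G_0\|\le C$ and $\|G-G_0\|\le\sqrt\zeta$. By polar decomposition, $G_0=R\,\OT^{1/2}U_0$ with $\|U_0\|\le1$. Proposition~\ref{PropStab} therefore gives
\[
G_0SG_0=U_0^\top\,\OT^{1/2}B\,\OT^{1/2}\,U_0\succeq-(1-\eps_1)I.
\]
For large $\Delta$ it follows that $GSG\succeq-(1-\eps_1/2)I$. By Step~2, the matrix $U=G^{-1}R\Pi$ has norm at most $1$. Since $\Pi^\top B\Pi=U^\top GSG\,U$, Property (R3) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThObl}]
Condition on $\mathcal G$ and suppose that $\mathcal R$ holds. Write the exponent in Lemma~\ref{LemKempe} as $-\sigma^\top\widehat J\sigma/2$, where $\widehat J$ is the symmetric matrix of this quadratic form. A chain has at most $L{+}1$ vertices and the graph is simple. Hence the entries of $\widehat J$ are $O(L^2/\Delta)$ and its absolute row sums are $O(L)$. By (R1), the absolute row sums of $\widehat J-\Pi^\top B\Pi$ are $O(L\Delta^{-1/5})$.

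Let $J$ be $\widehat J$ with its diagonal removed, which does not change the law of $\sigma$. By (R3), and since $L\le\Delta^{1/20}$,
\[
J\succeq-(1-\eps_1/4)I,\qquad\max_i\sum_jJ_{ij}^2=O(L^3/\Delta).
\]
So Proposition~\ref{PropIsing} applies with $\kappa=\eps_1/4$.

Fix a vertex $u$. Relation~\eqref{Spin} and the bound $0\le m_e-m_e^\circ\le2$ give
\[
\Lambda_u(T,c')-\Lambda_u(T,c)=\sum_{e=uv\le T}\frac{s_v(e)}{m_e^\circ}+O(1/\Delta)=\theta\cdot\sigma+O(1/\Delta),
\]
where the vector $\theta$ is $\mathcal G$-measurable. It satisfies $\sum_i|\theta_i|\le C$ and $\max_i|\theta_i|\le CL/\Delta$, so $|\theta|^2\le CL/\Delta$. Proposition~\ref{PropIsing} yields
\begin{equation}\label{Final}
\P\big(\mathcal R,\ |\Lambda_u(T,c)-\Lambda_u(T,c')|>\eta\big)\le\exp(-\Delta^{1/5}).
\end{equation}

On $\{\tau=T\}\cap\Omega_\eta$ we have $T<\tau_0$, so only the last condition in the definition of a good time can fail at $T$. Sum Proposition~\ref{PropReg} and Relation~\eqref{Final} over $T\le N\Delta$, over the pairs of colors and over $u$. This gives
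\[
\P(\tau<\infty)\le\P(\Omega_\eta^c)+N^2\Delta k^2\big(e^{-L/20}+e^{-\Delta^{1/5}}\big).
\]
By Lemma~\ref{LemZ}, the right-hand side is at most $N^2\exp(-\Delta^{a/40})$ for large $\Delta$.
\end{proof}

\section{The Threshold for Adaptive Adversaries}\label{SecAd}
Lemma~\ref{LemKempe} is not available under Assumption~A, because exchanging the two colors of a chain may change the later edges. We return to System~\eqref{Sys}.

\subsection{Contraction above the Threshold}

\begin{theorem}[Adaptive Upper Bound]\label{ThUp}
For $\eps>0$ there is $C_\eps$ such that the following holds. If $\Delta\ge C_\eps$ and $k\ge(\alpha_a{+}\eps)\Delta$, then, under Assumption~A, the randomized greedy algorithm fails with probability at most $N^2\exp(-\Delta/C_\eps)$.
\end{theorem}

\begin{proof}
We show that, for a small constant $\eta=\eta(\eps)$, the event $\Omega_\eta$ of Lemma~\ref{LemZ} implies $\tau_0=\infty$. The argument is deterministic on this event.

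The function $\psi(b)=\max(b,e^{-b}{-}1)$ is convex, with $\psi(0)=0$ and $\psi(b)\ge|b|$. It satisfies
\begin{equation}\label{Psi}
\psi(e^{-b}-1)\le\psi(b).
\end{equation}
This is an equality for $b\le0$. For $b>0$ it amounts to $1-e^{-b}\le\log(1{+}b)$, which follows by comparing derivatives.

For $t<\tau_0$, define recursively the scalars $\lambda_u$ and the functions $b_u$ on $[k]$ by
\[
\lambda_u(t)=\sum_{e=uv\le t}w_{e,u},\qquad w_{e,u}=\frac{e^{-\lambda_v(e-)}}{m_e},\qquad b_u(t)=\Lambda_u(t)-\lambda_u(t).
\]
Then $0\le w_{e,u}\le200/k$ and $|b_u|\le200$. In the sums below, $e=uv$ runs over the edges at $u$ up to the current time, and $Z_v,b_v$ are taken at time $e-$. System~\eqref{Sys} becomes
\begin{equation}\label{Rec}
b_u=\sum_ew_{e,u}Z_v\big(e^{-b_v}-1\big)+Y_u,\qquad Y_u=\sum_ew_{e,u}(Z_v-1).
\end{equation}
The neighbors $v$ are distinct. Expanding the square on $\Omega_\eta$ gives $\av{Y_u^2}\le C(\eta+1/k)$, whatever the dependence of the weights on the past.

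The assumption on $k$ provides $\rho_0=\rho_0(\eps)<1$ with $\log(k/(k{-}\Delta))\le\rho_0$. Fix $\rho_0<\rho_1<\rho_2<1$, then $p\ge2$ such that $e^{200}\rho_2^{p-1}\le1/2$. We choose $\beta$ small, and after that $\eta$ small. We prove by induction on $t$ that $t<\tau_0$ and
\begin{equation}\label{Ind}
\av{\psi(b_u(s))^p}\le\beta\qquad\text{for all }u\text{ and all }s\le t.
\end{equation}
This holds for $t=0$. If it holds for $t$, then at all times $s\le t$ and for all $u\ne v$,
\[
n_u=ke^{-\lambda_u}\big(1+O(\eta+\beta^{1/p})\big),\qquad|F_u\cap F_v|=ke^{-\lambda_u-\lambda_v}\big(1+O(\eta+\beta^{1/p})\big).
\]
Since $n_u\ge k/e$, this implies $t{+}1<\tau_0$. It also gives $w_{e,u}=(1+O(\eta+\beta^{1/p}))/n_u(e-)$ for the edges $e\le t{+}1$ at $u$. As $\sum_e1/n_u(e-)\le\rho_0$, we get $\lambda_u(t{+}1)\le\rho_1$ for small $\beta$ and $\eta$.

Consider, at time $t{+}1$, a color for which $|Y_u|\le\rho_2-\rho_1$. For this color, $\sum_ew_{e,u}Z_v=\lambda_u+Y_u\le\rho_2<1$. Convexity and Relations~\eqref{Psi} and~\eqref{Rec}, followed by H\"older's inequality, give
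\[
\psi(b_u-Y_u)^p\le\Big(\sum_ew_{e,u}Z_v\,\psi(b_v)\Big)^p\le\rho_2^{p-1}e^{200}\sum_ew_{e,u}\,\psi(b_v)^p.
\]
The function $\psi^p$ is bounded and Lipschitz on $[-201,201]$. Hence there is $C'$, depending only on $p$ and $\rho_2-\rho_1$, such that
\[
\psi(b_u)^p\le\frac12\sum_ew_{e,u}\,\psi(b_v)^p+C'|Y_u|
\]
for \emph{every} color; for the remaining colors the last term alone suffices. Averaging over the colors gives $\av{\psi(b_u)^p}\le\beta/2+CC'\sqrt{\eta+1/k}$. This is at most $\beta$ for $\eta$ small and $k$ large, so Relation~\eqref{Ind} holds for $t{+}1$.
\end{proof}

\subsection{Amplification below the Threshold}

\begin{theorem}[Adaptive Lower Bound]\label{ThLow}
For $\eps>0$ there is $C_\eps$ such that the following holds. If $\Delta\ge C_\eps$, $k\le(\alpha_a{-}\eps)\Delta$ and $N\ge\exp(C_\eps\log^2\Delta)$, then some adaptive adversary makes the randomized greedy algorithm fail, on a bipartite graph, with probability at least $1-N^{-1/2}$.
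\end{theorem}

\begin{proof}
Choose $\theta\in(0,1/10)$, depending only on $\eps$, such that $\Delta/k\ge1-1/e+3\theta$. Constants may depend on $\theta$. Put $d=\lceil(1-1/e+\theta)k\rceil$ and $s=\lceil\theta k\rceil$, so that $d+s\le\Delta$.

Fix two disjoint sets $\mathcal S,\mathcal S'$ of $h=\lfloor k/2\rfloor$ colors. The \emph{type} of an urn $F$ is $(y,y')=(|F\cap\mathcal S|/h,\,|F\cap\mathcal S'|/h)$, and its \emph{bias} is $(y-y')/(y+y')$. There are at most $k^2$ types. For a vertex of degree $d$, we have $(y+y')/2=1/e-\theta+O(1/k)$.

Say that a type is \emph{available at cost $M$} if there is an adaptive strategy with the following properties. It builds a forest of maximum degree at most $d{+}1$ on new vertices, and uses at most $M$ of them in expectation. Its decisions depend on the colors only through types. It stops either at a failure of the algorithm, or by designating a vertex of degree $d$ with this type.

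In the second case, by symmetry, the designated urn is uniform among the sets of size $k{-}d$ with this type. Separate runs of the strategy are independent. If a type is available, so is the type with $\mathcal S$ and $\mathcal S'$ exchanged.

\medskip\noindent\emph{Step 1: a first bias.}
The center of a star with $d$ leaves has a uniform urn. Fix a constant $K$. By the central limit theorem for the hypergeometric law, the bias of this urn exceeds $K/\sqrt k$ with probability bounded away from $0$. Repeating the star shows that some type with such a bias is available at cost $k^4$.

\medskip\noindent\emph{Step 2: amplification.}
We claim that there are constants $K$ and $\kappa\in(0,\theta)$ such that, if a type of bias $\delta\in[K/\sqrt k,\,1{-}\theta]$ is available at cost $M$, then a type of bias at least $(1{+}\kappa)\delta$ is available at cost $k^4M$.

Produce $d$ vertices of the given type, then join a new vertex $u$ to them one after the other. Let $(y,y')$ be the current type of $u$, and let
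\[
\Phi=(1-\delta)\log y-(1+\delta)\log y'.
\]
This process starts at $0$. Stop it at a failure or when $|\Phi|>1$. Until then, $\max(y,y')\ge1/4$ and $1-\delta\ge\theta$, so both $y$ and $y'$ are bounded below by a positive constant.

The urn of the next neighbor is independent of the urn of $u$. Their numbers of common colors in $\mathcal S$ and in $\mathcal S'$ are hypergeometric, with means of order $k$ and variances $O(k)$. Up to $O(k^{-1/2})$, the next color therefore lies in $\mathcal S$ and in $\mathcal S'$ with respective probabilities
\[
\frac{(1+\delta)y}{(1+\delta)y+(1-\delta)y'}\qquad\text{and}\qquad\frac{(1-\delta)y'}{(1+\delta)y+(1-\delta)y'}.
\]
Up to $O(k^{-2})$, the corresponding increments of $\Phi$ are $-(1{-}\delta)/(hy)$ and $(1{+}\delta)/(hy')$. So $\Phi$ has increments $O(1/k)$ and drift $O(k^{-3/2})$ per step, and its final value satisfies $\E|\Phi|\le C/\sqrt k$. With probability at least $1/2$, either the algorithm fails, or $u$ reaches degree $d$ with $|\Phi|\le2C/\sqrt k$.

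In the latter case, put $x=(y+y')/2$ and $w=\frac12\log(y'/y)$. Then $|w|$ is bounded, and
\[
\Phi=-2w+2\delta\big(\log(1/x)+\log\cosh w\big),\qquad\log(1/x)\ge1+2\theta.
\]
For $K$ large enough, this gives $w\ge\delta(1+\theta+\log\cosh w)>0$. Now $1+\log\cosh w\ge w\coth w$ for $w>0$. Indeed the difference vanishes at $0$, and its derivative is $(w\cosh w-\sinh w)/(\sinh^2w\cosh w)\ge0$. Multiplying by $\tanh(w)/w$, we obtain
\[
\frac{y'-y}{y'+y}=\tanh w\ge\delta\Big(1+\theta\,\frac{\tanh w}w\Big)\ge(1+\kappa)\delta.
\]
Hence there is one type with this property such that an attempt ends with a failure or with this type with probability at least $1/(2k^2)$. Repeat the attempt until this happens. The expected cost is at most $2k^2(dM+1)\le k^4M$. Exchanging $\mathcal S$ and $\mathcal S'$ proves the claim.

\medskip\noindent\emph{Step 3: forcing a failure.}
After $O(\log k)$ applications of Step~2, a type of bias greater than $1{-}\theta$ is available at cost $\exp(O(\log^2k))$. An urn of this type has at most $\theta k/4+1<s/2$ colors outside $\mathcal S$.

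Produce $s$ vertices of this type and $s$ vertices of the exchanged type, and present the complete bipartite graph between the two groups. The degrees remain at most $d+s\le\Delta$. Counting at the first group, fewer than $s^2/2$ of these edges can receive a color outside $\mathcal S$. Counting at the second group, fewer than $s^2/2$ can receive a color in $\mathcal S$. So the algorithm fails.

The whole strategy uses $\exp(O(\log^2\Delta))\le\sqrt N$ vertices in expectation. By Markov's inequality, it runs out of vertices with probability at most $N^{-1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S.~Aida and D.~Stroock, \emph{Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities}, Math. Res. Lett. \textbf{1} (1994), 75--86.

\bibitem{BMN} A.~Bar-Noy, R.~Motwani, and J.~Naor, \emph{The greedy algorithm is optimal for on-line edge coloring}, Inform. Process. Lett. \textbf{44} (1992), 251--253.

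\bibitem{Bennett} G.~Bennett, \emph{Schur multipliers}, Duke Math. J. \textbf{44} (1977), 603--639.

\bibitem{BSVW24} J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc, \emph{Online edge coloring is (nearly) as easy as offline}, STOC 2024, arXiv:2402.18339.

\bibitem{BSVW25} J.~Blikstad, O.~Svensson, R.~Vintan, and D.~Wajc, \emph{Online edge coloring: Sharp thresholds}, 2025, arXiv:2507.21560.

\bibitem{BLO} M.~Boban, A.~Li, and S.~Oveis Gharan, \emph{Rank-1-perturbed trickledown theorems: Mixing time of Glauber dynamics for the Sherrington--Kirkpatrick model up to $\beta\le\frac12+\varepsilon$}, 2026, arXiv:2609.13138.

\bibitem{BCDP} A.-S. Boudou, P.~Caputo, P.~Dai Pra, and G.~Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. \textbf{232} (2006), 222--258.

\bibitem{CPW} I.~R. Cohen, B.~Peng, and D.~Wajc, \emph{Tight bounds for online edge coloring}, FOCS 2019, arXiv:1904.09222.

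\bibitem{DGS} A.~Dudeja, R.~Goswami, and M.~Saks, \emph{Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs}, SODA 2025, arXiv:2406.13000.

\bibitem{KLSST} J.~Kulkarni, Y.~P. Liu, A.~Sah, M.~Sawhney, and J.~Tarnawski, \emph{Online edge coloring via tree recurrences and correlation decay}, STOC 2022.

\bibitem{SW} A.~Saberi and D.~Wajc, \emph{The greedy algorithm is not optimal for on-line edge coloring}, ICALP 2021, arXiv:2105.06944.

\bibitem{SR} W.~Sun and Ph.~Robert, \emph{Analysis of large urn models with local mean-field interactions}, 2018, arXiv:1802.05064.

\bibitem{Tropp} J.~A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. \textbf{16} (2011), 262--270.

\bibitem{Wang} S.~Wang, \emph{Optimal mixing of Glauber dynamics for the Sherrington--Kirkpatrick model at $\beta<1/2$}, 2026, arXiv:2608.22159.

\end{thebibliography}

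\end{document}
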